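\documentclass[11pt,leqno]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The rational homotopy types of simply connected symplectic $6$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve in dimension $6$ the rational form of Thurston's realization
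problem. A simply connected compact $6$-manifold has the rational homotopy
type of a compact symplectic manifold if and only if it has a cohomology
class of degree $2$ with non-zero cube.
\end{abstract}

\section{Introduction}\label{sec:intro}

A compact symplectic $2n$-manifold is almost complex and has a class
$a\in H^2$ with $a^n\neq0$. Thurston \cite{Th} conjectured the converse. It
is false in dimension $4$ \cite{Ta} and open in higher dimensions
\cite[Conjecture 6.1]{El}. The rational form of the problem asks which
cohomology algebras, and which rational homotopy types, belong to compact
symplectic manifolds (see \cite{LO,TO}). It has mostly been approached by
showing that some property of K\"ahler manifolds can fail. McDuff \cite{Mc1}
did this for the hard Lefschetz property of simply connected manifolds.
Babenko and Taimanov \cite{BT} did it for formality in dimensions at least
$10$, and Fern\'andez and Mu\~noz \cite{FM} in dimension $8$.

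In dimension $6$ all simply connected compact manifolds are formal
\cite{NM}, so the problem is to decide which cubic forms on $H^2$ occur, and
with which third Betti numbers. For K\"ahler manifolds there are restrictions
on the cubic form \cite{OV}. On the symplectic side, Halic \cite{Ha} realized
all admissible Chern numbers, and Fine and Panov \cite{FP1} found simply
connected examples with $c_1=0$ and $b_3=0$. There are also general existence
results, for fundamental groups \cite{Go}, for maps of positive degree onto a
given manifold \cite{FP2}, and for symplectic forms with a singular point
\cite{EMu}. None of them prescribes the cohomology algebra of a smooth compact
symplectic manifold. We prove that in dimension $6$ the obvious condition is
the only one.

\begin{theorem}\label{thm:main}
Let $\mathcal H$ be a finite-dimensional graded commutative $\QQ$-algebra
satisfying Poincar\'e duality in dimension $6$, with $\mathcal H^0=\QQ$ and
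$\mathcal H^1=0$. Suppose that $a^3\neq0$ for some $a\in\mathcal H^2$. Then
there is a simply connected compact symplectic $6$-manifold $(M,\omega)$ with
$H^*(M;\QQ)\cong\mathcal H$. The class $[\omega]$ can be taken arbitrarily
close to $a$.
\end{theorem}

By formality, this classifies the rational homotopy types of simply connected
compact symplectic $6$-manifolds. Every non-zero cubic form occurs together
with every even value of $b_3$, including $b_3=0$. When $b_2=1$ our manifolds
have $c_1=0$, so one of them is a symplectic Calabi--Yau manifold with the
rational homotopy type of $\PP^3$. We do not control the torsion in homology,
and we do not settle Thurston's conjecture for a given smooth manifold.

To build $M$ we take two copies of a projective threefold $Y$ and glue them
along a surface $D$, after blowing up one copy along a long sequence of
surfaces $C_j\subset D$. The number and genera of the $C_j$ fix the Euler
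characteristic. Between two consecutive blow-ups we may move $D$ by a Dehn
twist. A well chosen twist lowers $b_2$ by one and $b_3$ by two, and it
preserves the cubic form on the classes which survive. When $D$ has enough
Lagrangian spheres, the surviving subspace can be prescribed. So it is enough
to start from a cubic form which contains the required one.

The gluing is the symplectic sum of Gromov and Gompf \cite{Go}. The sequence
of blow-ups is a version of the cobordisms with circle action used by McDuff
\cite{Mc2}. When $D$ is a K3 surface, the sum is a symplectic analogue of the
smoothings of Kawamata and Namikawa \cite{KN}. Removing homology by surgeries
which keep the Euler characteristic is the idea of reverse engineering in
dimension $4$ \cite{FPS}. Our supply of Lagrangian spheres comes from the work
of Ebeling and Beauville on monodromy \cite{Eb,Be}, and from sections
concentrated along isotropic submanifolds, as in \cite{DS,AGM}.

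\section{A family of simply connected symplectic $6$-manifolds}
\label{sec:family}

Cohomology has rational coefficients unless we say otherwise. Let $Y$ be a
simply connected smooth complex projective threefold, let $h$ be a very ample
class, and let $\omega_Y$ be the corresponding Fubini--Study form. Let
$D\subset Y$ be a smooth ample surface, and put $\omega_D=\omega_Y|_D$. By the
Lefschetz theorems, $D$ is simply connected, $H^2(Y;\ZZ)$ is a primitive
sublattice of the unimodular lattice $\Lambda=H^2(D;\ZZ)$, and
$$
 A=H^2(Y)\subset\Lambda_\QQ=\Lambda\otimes\QQ
$$
is a non-degenerate subspace. We identify $\Lambda$ with $H_2(D;\ZZ)$. We write
$x\cdot y$ and $x^2$ for intersection numbers in $D$, and $\la xyz\ra$ for
triple products in $Y$. Let $N\in A$ be the class of $D$.

Let $\cU$ be the set of closed $2$-forms on $D$ which tame its complex
structure. It is convex and $C^0$-open, and its elements are symplectic. By
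Moser's theorem, cohomologous elements of $\cU$ are isotopic.

\begin{definition}
A {\em chain} consists of classes $C_1,\dots,C_m\in\Lambda$, none of them in
$A$, and isometries $g_1,\dots,g_{m-1}$ of $\Lambda$, such that
$$
 C_1+\dots+C_m=2N,\qquad g_jN_j=N_j,\qquad
 \text{where } N_j=N-C_1-\dots-C_j .
$$
Put $g_0=\mathrm{id}$ and $N_0=N$. A {\em solution} of the chain is an element
$x=(x_0;e_1,\dots,e_m)$ of $A\times\QQ^m$ such that the classes
$$
 x_j=g_{j-1}x_{j-1}-e_jC_j,\qquad 1\leq j\leq m,
$$
satisfy $x_m\in A$. The vector space of solutions is denoted by $\Sol$.
\end{definition}

There is always the solution $\vartheta=(N;1,\dots,1)$, for which
$\vartheta_j=N_j$. A class $y\in A$ fixed by all the $g_j$ gives the solution
$(y;0,\dots,0)$, which we also call $y$. For a solution $x$ we set $e_{m+1}=0$
and
$$
 \kappa_j(x)=g_{j-1}x_{j-1}-e_jN_{j-1}=x_j-e_jN_j\quad(1\le j\leq m),
 \qquad \kappa_{m+1}(x)=x_m .
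$$
If $g_jx_j=x_j$ for $1\le j<m$, then
\begin{equation}\label{eq:kappa}
 \kappa_{j+1}(x)=\kappa_j(x)+(e_j-e_{j+1})N_j ,\qquad 1\leq j\leq m.
\end{equation}

\begin{definition}
A solution $x$ is {\em positive} if the following conditions hold.
\begin{enumerate}
\item[(P1)] $e_1>\dots>e_m>0$, and $g_jx_j=x_j$ for $1\leq j<m$.
\item[(P2)] Each $\kappa_j(x)$ is the class of a form $\omega_j\in\cU$. The
forms $\omega_1$ and $\omega_{m+1}$ are restrictions of symplectic forms on
$Y$ which induce its complex orientation.
\item[(P3)] For $1\leq j\leq m$, the class $C_j$ is represented by a connected
symplectic surface in $(D,\omega_j)$, and $g_{j-1}$ is induced by a
symplectomorphism of $(D,\omega_j)$.
\end{enumerate}
\end{definition}

Condition (P3) depends only on the class of $\omega_j$ in $\cU$. So it may be
checked with a different representative for $C_j$ and for each factor of
$g_{j-1}$. We use the name $C_j$ also for the surface.

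\begin{proposition}\label{prop:manifold}
Suppose that a chain has a positive solution. Then there is a simply connected
compact symplectic $6$-manifold $M$ with
\begin{equation}\label{eq:chi}
 H^2(M)=\Sol/\QQ\vartheta,\qquad
 \chi(M)=2\chi(Y)-2\chi(D)+\sum_{j=1}^m\chi(C_j).
\end{equation}
The symplectic class is the given positive solution, and the cube of any
solution $x$ is
\begin{equation}\label{eq:cube}
 \la x_0^3\ra+\la x_m^3\ra+\sum_{j=1}^m
 \Big(e_j^3\,(C_j+N_{j-1})\cdot C_j-3e_j^2\,(g_{j-1}x_{j-1})\cdot C_j\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $x$ be the positive solution. We construct symplectic manifolds
$(Y_j,\Omega_j)$, for $0\leq j\leq m$, each containing $(D,\omega_{j+1})$ as a
symplectic submanifold $D_j$ with normal Euler class $N_j$. Start with $Y_0=Y$
and the form which extends $\omega_1$.

Suppose that $Y_{j-1}$ is given. Compose the embedding of $D$ with a
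symplectomorphism of $(D,\omega_j)$ which acts as $g_{j-1}$ on cohomology. The
normal Euler class is still $N_{j-1}$. Let $Y_j$ be the blow-up of $Y_{j-1}$
along $C_j$, with exceptional divisor $E_j$, and let $D_j$ be the proper
transform of $D_{j-1}$. By Lemma \ref{lem:inflate}(ii) below, for small
$\epsilon>0$ there is a symplectic form on $Y_j$ whose restriction to $D_j$ is
a form $\sigma\in\cU$ of class $\kappa_j(x)+\epsilon N_j$. Put
$s=e_j-e_{j+1}-\epsilon>0$. By \eqref{eq:kappa}, the form
$(\omega_{j+1}-\sigma)/s$ represents $N_j$. So Lemma \ref{lem:inflate}(i) gives
$\Omega_j$. By induction,
$$
 [\Omega_j]=x_0-e_1E_1-\dots-e_jE_j-e_{j+1}[D_j].
$$

The normal Euler class of $D_m\subset Y_m$ is $-N$. The second copy of $Y$,
with the form extending $\omega_{m+1}$, contains $D$ with normal Euler class
$N$. Let $M$ be the symplectic sum of $Y_m$ and $Y$ along $D$
\cite[Theorem 1.4]{Go}. It is the union of the complements $M_-\subset Y_m$ and
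$M_+\subset Y$ of tubular neighbourhoods of $D$, glued along a circle bundle
$S$. The formula for $\chi(M)$ follows. The groups $\pi_1(M_\pm)$ are normally
generated by the fibre of $S$. This fibre bounds a disc in $M_-$, because a
fibre of $E_m\to C_m$ is a sphere meeting $D_m$ once. Hence $\pi_1(M)=1$.

We have $H^1(S)=0$ and $H^2(S)=\Lambda_\QQ/\QQ N$. Since $H^1(D)=0$, we also
have $H^2(M_-)=H^2(Y_m)/\QQ[D_m]$ and $H^2(M_+)=A/\QQ N$. By the
Mayer--Vietoris sequence, a class on $M$ is therefore a pair of classes on
$Y_m$ and $Y$ with the same restriction to $D$, taken modulo $([D_m],-N)$. A
general class $x_0-\sum e_jE_j$ on $Y_m$ restricts to $x_m$ on $D$. So the
pairs are the solutions, and $([D_m],-N)$ is $\vartheta$. The symplectic class
is the pair $([\Omega_m],\kappa_{m+1}(x))$, that is, $x$.

Finally, such a pair is a class on $Y_m\cup_DY$, which is pulled back by the
map from $M$ that collapses the fibres of $S$. So its cube is the sum of the
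cubes on $Y_m$ and on $Y$. For the blow-up along a surface $C$ with normal
bundle $\nu$ we have $(X-eE)^3=X^3-3e^2X(C)+e^3\deg\nu$. Applying this $m$
times gives \eqref{eq:cube}.
\end{proof}

\begin{lemma}\label{lem:inflate}
Let $(X,\Omega)$ be a compact symplectic $6$-manifold containing $D$, with
normal Euler class $N'$ and with $\sigma=\Omega|_D\in\cU$.
\begin{enumerate}
\item[(i)] Let $\nu$ be a closed form of class $N'$, and let $s>0$ satisfy
$\sigma+s\nu\in\cU$. Then $X$ has a symplectic form of class $[\Omega]+s[D]$
which restricts to $\sigma+s\nu$.
\item[(ii)] Let $C\subset(D,\sigma)$ be a connected symplectic surface, and let
$\widetilde D$ be the proper transform of $D$ in the blow-up of $X$ along $C$.
It is a copy of $D$ with normal Euler class $N'-C$. For all small $\epsilon>0$
the blow-up has a symplectic form of class $[\Omega]+\epsilon[\widetilde D]$
whose restriction to $\widetilde D$ lies in $\cU$.
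\end{enumerate}
\end{lemma}

\begin{proof}
Both operations are standard (see \cite{MS}). We recall them in order to follow
the form on $D$. By the neighbourhood theorem, $\Omega=\sigma+d(r\theta)$ near
$D$. Here $r\in[0,r_0]$ is the area coordinate in the normal discs, and
$\theta$ is a connection form with $d\theta=-\nu$. Replace $r\theta$ by
$\rho(r)\theta$, where $\rho'>0$, $\rho=r-s$ near $0$, and $\rho=r$ near $r_0$.
The new form is $\sigma-\rho\nu+\rho'dr\wedge\theta$. It is smooth along $D$.
For small $r_0$ it is non-degenerate, since $\sigma-\rho\nu\in\cU$. This proves
(i).

For (ii), first apply (i) with $s=\epsilon$ and $\rho=r-\epsilon\chi(r)$, where
$\chi$ is a fixed cut-off function. The resulting forms depend smoothly on
$\epsilon$. So, for small $\epsilon$, the surface $C$ has standard
neighbourhoods of a uniform size, in which $D$ is a line subbundle of the normal
bundle of $C$. Now blow up with size $\epsilon$. The class becomes
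$[\Omega]+\epsilon[D]-\epsilon E=[\Omega]+\epsilon[\widetilde D]$. The proper
transform is the symplectic cut of $D$ at the level $r_1=\epsilon$, where
$r_1,\theta_1$ are the area coordinate and the connection form on the normal
bundle of $C$ in $D$. Using the coordinate $r_1+\epsilon\chi(r_1)$, we identify
this cut with $D$ carrying its previous form plus
$\epsilon\,d(\chi(r_1)\theta_1)$. As $\epsilon\to0$ this form tends to
$\sigma$, so it lies in $\cU$.
\end{proof}

\section{Cohomology of the constructed manifolds}\label{sec:cohomology}

We now choose the isometries $g_j$ so that $H^2(M)$ becomes a prescribed
subspace. From here on $\Lambda$ will be even and indefinite. Thus
$\Lambda\cong U^r\oplus\Lambda_0$, where $U$ is the hyperbolic plane,
$r=\min(b^+,b^-)$, and $\Lambda_0$ is a sum of copies of $E_8$ or of $E_8(-1)$.
A {\em root} is a vector $\delta$ with $\delta^2=-2$. Its reflection is
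$r_\delta(x)=x+(x\cdot\delta)\delta$. A Lagrangian sphere in $D$ represents a
root, and its Dehn twist is a symplectomorphism inducing the reflection
\cite{Se}. Orthogonal complements are taken in $\Lambda$ or in $\Lambda_\QQ$,
according to the context.

\begin{lemma}\label{lem:lattice}
{\rm (i)} The orthogonal complement of any $p\leq r-1$ vectors of $\Lambda$
contains a copy of $U^{r-p}\oplus\Lambda_0$.

{\rm (ii)} Let $T$ be an even lattice, possibly degenerate, which contains
$U\oplus U$ or $U\oplus E_8(-1)$. Let $F$ be a non-zero homogeneous polynomial
on $T\otimes\QQ$. Then there is a root $\delta\in T$ with $\delta\cdot T=\ZZ$
and $F(\delta)\neq0$.
\end{lemma}

\begin{proof}
In an even unimodular lattice containing $U^2$, primitive vectors with the same
square are equivalent under isometries \cite{Wa}. So we can move the first
vector into the first copy of $U$. Then we move the component of the second
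vector in the remaining summands into the second copy, and so on. This gives
(i).

For (ii), write $T=U\oplus T'$, and let $u,u'$ be the standard basis of $U$. The
lattice $T'$ represents all negative even integers. For each integer
$\alpha\geq1$ choose $y_\alpha\in T'$ with $y_\alpha^2=-2-2\alpha$. For
$y\in y_\alpha+\alpha^2T'$, the number $\beta=-(2+y^2)/2\alpha$ is an integer
congruent to $1$ modulo $\alpha$. Then $\delta=y+\alpha u+\beta u'$ is a root
with $\delta\cdot T=\ZZ$. These pairs $(y,\alpha)$ are Zariski dense, so these
roots are Zariski dense in the quadric $\delta^2=-2$. The cone over this quadric
is dense in $T\otimes\CC$, so $F$ does not vanish on all of them.
\end{proof}

\begin{proposition}\label{prop:reglue}
Consider a chain in which all the $g_j$ are the identity. Let $V$ be a space of
solutions containing $\vartheta$, and put $V_j=\{x_j\mid x\in V\}$. Suppose
that:
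\begin{enumerate}
\item[(a)] the span of $A$ and $C_1,\dots,C_m$ is non-degenerate;
\item[(b)] for $2\leq j\leq m-1$, the map $V\to\Lambda_\QQ/\QQ C_j$ given by
$x\mapsto x_j$ is injective;
\item[(c)] $2\dim A+m-\dim V\leq\rk\Lambda$;
\item[(d)] either $r\geq\dim V+2$, or $\Lambda$ is the K3 lattice and
$\dim V=2$.
\end{enumerate}
Then the $g_j$ can be changed so that $\Sol=V$. Each new $g_j$ is a product of
reflections in roots $\delta\in V_j^\perp$ with $\delta\cdot V_j^\perp=\ZZ$.
\end{proposition}

Such isometries fix $V_j$ pointwise. Hence, for $x\in V$, the classes $x_j$ and
$\kappa_j(x)$ and the cube \eqref{eq:cube} are the same for the new chain as for
the old one.

\medskip

\begin{proof}
We insert one reflection at a time. Given $(x_0,e,x')\in A\times\QQ^m\times A$
and $1\leq j\leq m-1$, we can compute $g_jx_j$ in two ways. Running the
recursion forwards from $x_0$ gives a class $L_j$. Running it backwards from
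$x_m=x'$ gives a class $R_j$. The linear map $\Phi_j=L_j-R_j$ has kernel $\Sol$,
and $\Phi_{j+1}=g_{j+1}\Phi_j$. So the images $S_j$ of the $\Phi_j$ are
isometric to each other, and
\begin{equation}\label{eq:dim}
 \dim S_j=2\dim A+m-\dim\Sol .
\end{equation}
The space $S_j$ contains all the values of $L_j$, and hence contains $V_j$.
Initially $S_j$ is non-degenerate, by (a). We will preserve this property.

Suppose that there is a solution $x\notin V$. We claim that $x_j\notin V_j$ for
some $1\leq j\leq m-1$. Otherwise $x_j=v^{(j)}_j$ with $v^{(j)}\in V$. For
$2\leq j\leq m-1$ we then have, modulo $C_j$,
$$
 v_j^{(j)}=x_j\equiv g_{j-1}x_{j-1}=v^{(j-1)}_{j-1}\equiv v^{(j-1)}_j .
$$
By (b), all the $v^{(j)}$ are equal to one element $v$. The solution $x-v$ has
zero components for $1\leq j\leq m-1$. As $C_1,C_m\notin A$, this forces
$x-v=0$. The claim follows.

Fix such a $j$, and let $T=V_j^\perp$. Since $g_j$ fixes $V_j$, the class
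$g_jx_j$ is not in $V_j$. So the linear form $\delta\mapsto\delta\cdot g_jx_j$
is non-zero on $T$. By (c) and \eqref{eq:dim}, the non-degenerate space
$S_j^\perp$ is non-zero. It is contained in $T\otimes\QQ$. So the square of the
orthogonal projection of $\delta$ to $S_j^\perp$ is a non-zero quadratic form on
$T$. By (d) and Lemma \ref{lem:lattice}, there is a root $\delta\in T$ with
$\delta\cdot T=\ZZ$ on which neither form vanishes. Then $\delta\notin S_j$, and
$S_j+\QQ\delta$ is non-degenerate.

Replace $g_j$ by $r_\delta g_j$. The map $\Phi_j$ becomes
$\Phi_j+(L_j\cdot\delta)\delta$. Since $\delta\notin S_j$, the new solutions are
the old solutions with $L_j\cdot\delta=0$. They form a hyperplane which contains
$V$ and does not contain $x$. By \eqref{eq:dim}, the new image is the whole of
$S_j+\QQ\delta$. We repeat this step until $\Sol=V$.
\end{proof}

\section{A surface with many Lagrangian spheres}\label{sec:spheres}

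In this section we assume that $H_2(Y;\ZZ)$ is torsion free and that $h$ is
primitive. We take $D$ in the class
$$
 N=kh+c_1(Y),\qquad k \text{ even and large}.
$$
Then $K_D=kh$, so $\Lambda$ is even. Moreover $\chi(D)=\la h^3\ra k^3+O(k^2)$
and $p_g(D)=\frac16\la h^3\ra k^3+O(k^2)$, so $r\to\infty$ as $k\to\infty$. The
smooth members of the linear system form a connected family. By Moser's theorem
they are symplectomorphic, by maps compatible with the restriction of classes
from $Y$.

We use the following result of Ebeling \cite[\S5.3]{Eb}; see also \cite{Be}. A
{\em vanishing lattice} is an even lattice $\Gamma$ with a set of roots $\Delta$
such that $\Delta$ generates $\Gamma$, is a single orbit of the group generated
by its reflections, and contains two elements with product $1$. It is
{\em complete} if $\Delta$ contains six elements with a certain fixed
intersection matrix. Six such elements exist among the vanishing cycles of the
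singularity $x^3+y^3+z^4$. The result says that, for a complete vanishing
lattice,
\begin{equation}\label{eq:ebeling}
 \Delta=\{\delta\in\Gamma\mid\delta^2=-2,\ \delta\cdot\Gamma=\ZZ\}.
\end{equation}

\begin{proposition}\label{prop:roots}
For all large even $k$, every root $\delta\in h^\perp\subset\Lambda$ with
$\delta\cdot h^\perp=\ZZ$ is the class of a Lagrangian sphere in $(D,\omega_D)$.
\end{proposition}

\begin{proof}
Let $B=A^\perp$, which is the kernel of the surjection
$H_2(D;\ZZ)\to H_2(Y;\ZZ)$. By Lefschetz theory \cite{Vo}, the vanishing cycles
generate $B$ and form a single orbit $\Delta_0$ under their reflections. They
are classes of Lagrangian spheres \cite{Se}. For large $k$ the linear system
separates jets of high order. So it has a member whose only singular point is of
type $x^3+y^3+z^4$, and it induces a versal deformation of this point. Hence
$(B,\Delta_0)$ is a complete vanishing lattice, as in \cite{Be}.

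Choose a basis $\gamma_1,\dots,\gamma_n$ of the kernel of
$h\colon H_2(Y;\ZZ)\to\ZZ$. By Lemma \ref{lem:peak} below, $D$ contains $2n$
disjoint Lagrangian spheres $L_i,L_i'$, where $L_i$ and $L_i'$ are both
homologous to $\gamma_i$ in $Y$. We claim that $L_i\cdot B=\ZZ$ or
$L'_i\cdot B=\ZZ$.

We have $L_i-L_i'\in B$ and $L_i\cdot(L_i-L_i')=-2$. So if
$L_i\cdot B\neq\ZZ$, then $L_i\cdot B=2\ZZ$. Since $\Lambda$ is unimodular and
$H^2(Y;\ZZ)$ is primitive, this means that $L_i\equiv x$ modulo $2\Lambda$ for
some $x\in H^2(Y;\ZZ)$. As $L_i$ is disjoint from all the $L'_j$, every
$x(\gamma_j)$ is even. Therefore $x$ is congruent to $0$ or to $h$ modulo $2$. A
root is not divisible by $2$, so $L_i\equiv h$. If the same held for $L_i'$,
then $(L_i-L_i')/2$ would be a vector of square $-1$ in the even lattice
$\Lambda$. This proves the claim, and we may assume that $L_i\cdot B=\ZZ$.

Choose $y\in B$ with $y\cdot L_i=1$. By Lemma \ref{lem:lattice}(i) there is a
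hyperbolic plane, with standard basis $u,u'$, orthogonal to $A$, $y$ and $L_i$.
For a suitable integer $\beta$ the vector $\delta=y+u+\beta u'$ is a root. It
lies in $\Delta_0$ by \eqref{eq:ebeling}, because $\delta\cdot u'=1$. Since
$\delta\cdot L_i=1$, we have $r_\delta r_{L_i}(\delta)=L_i$.

Let $\Delta$ be the orbit of $\Delta_0$ under the group generated by the
reflections in $\Delta_0$ and in the $L_i$. We have shown that $\Delta$ contains
the $L_i$. The $L_i$ and $B$ generate $h^\perp$, so $(h^\perp,\Delta)$ is a
complete vanishing lattice. Its elements are classes of Lagrangian spheres,
since the reflections are induced by Dehn twists. Now apply \eqref{eq:ebeling}.
\end{proof}

\begin{lemma}\label{lem:peak}
Given finitely many classes in $H_2(Y;\ZZ)$ on which $h$ vanishes, for all large
$k$ there is a smooth surface of class $kh+c_1(Y)$ containing disjoint
Lagrangian spheres which represent them.
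\end{lemma}

\begin{proof}
Since $Y$ is simply connected, the classes are represented by disjoint embedded
spheres. Over each of them $TY$ contains the trivial bundle $TS^2\otimes\CC$. By
Gromov's $h$-principle for subcritical isotropic embeddings
\cite[Chapter 12]{EMi}, we may assume that their union $Z$ is isotropic.

Let $\cL$ be the Hermitian line bundle with curvature form $\omega_Y$. Over $Z$
it has a parallel unit section $\tau$, whose image is isotropic in the contact
circle bundle of $\cL$. Closed isotropic submanifolds of a real analytic contact
manifold can be approximated by real analytic ones \cite[Chapter 6]{CE}. So we
may assume that $Z$ and $\tau$ are real analytic.

As $Z$ is totally real, it has a basis of Stein neighbourhoods $O$. We shrink
$O$ whenever needed. The complexification of $Z$ is a smooth closed complex
surface $\Sigma\subset O$, in which $Z$ is Lagrangian. Let $\nu$ be its normal
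bundle. Real analytic sections over $Z$ extend holomorphically to $\Sigma$. By
Cartan's Theorem B, for any holomorphic line bundle $\mathcal E$, a section of
$\nu^{-i}\otimes\mathcal E$ over $\Sigma$ is the leading term of a section of
$\mathcal E$ over $O$ which vanishes to order $i$ on $\Sigma$. We have
$\nu|_Z\cong K_Y^{-1}|_Z$, because $TZ\otimes\CC$ is trivial. Hence there is a
holomorphic section $\sigma$ of $K_Y^{-1}$ over $O$ which vanishes
transversally, with zero set $\Sigma$.

Extend $\tau$ holomorphically to $O$, and put $\varphi=-\log|\tau|^2$. Along $Z$
the form $\nabla\tau/\tau$ vanishes on $T\Sigma$, so it is a section of
$\nu^{-1}$. After multiplying $\tau$ by $e^{f_1}$, for a holomorphic function
$f_1$ vanishing on $\Sigma$, we get $\varphi=0$ and $d\varphi=0$ along $Z$. The
Hessian $Q$ of $\varphi$ along $Z$ then has $TZ$ in its kernel. Also,
$Q(v,v')+Q(Jv,Jv')$ is a positive multiple of the K\"ahler metric. It follows
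that $Q$ is positive definite on $JTZ$, and that $JTZ$ is $Q$-orthogonal to
$\nu=(T\Sigma)^\perp$. On $\nu$, the form $Q$ is the sum of a positive Hermitian
form and the real part of a section of $\nu^{-2}$. We remove the latter by
multiplying $\tau$ by $e^{f_2}$, where $f_2$ vanishes to second order on
$\Sigma$. After shrinking $O$, we have $\varphi>0$ on $O\setminus Z$.

Let $\chi$ be a cut-off function supported in $O$ and equal to $1$ near $Z$.
Choose $c>0$ such that $\varphi\geq2c$ on the support of $d\chi$. For large $k$,
H\"ormander's estimate gives a section $v_k$ of $\cL^k\otimes K_Y^{-1}$ with
$$
 \bar\partial v_k=\bar\partial(\chi\tau^k\sigma),\qquad
 \|v_k\|^2_{L^2}\leq \mathrm{const}\cdot e^{-2ck}.
$$
Then $\sigma_k=\chi\tau^k\sigma-v_k$ is holomorphic on $Y$. On a fixed
neighbourhood of $Z$ where $\chi=1$ and $\varphi<c$, the holomorphic sections
$v_k/\tau^k$ tend to zero in $L^2$. So $\sigma_k/\tau^k\to\sigma$ in $C^\infty$
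near $Z$. By Bertini's theorem we may perturb $\sigma_k$, keeping this
convergence, so that its zero set is smooth.

Near $Z$ this zero set is a graph over $\Sigma$. The forms which it induces on
$\Sigma$ converge to $\omega_Y|_\Sigma$ and are cohomologous to it. By Moser's
argument, for large $k$ the zero set contains a Lagrangian surface isotopic to
$Z$.
\end{proof}

\section{Realization of the cohomology algebras}\label{sec:realization}

Let $\mathcal H$ be as in Theorem \ref{thm:main}. Put $b=\dim\mathcal H^2$. The
pairing on $\mathcal H^3$ is skew and non-degenerate, so $\dim\mathcal H^3=2g$
for some $g\geq0$. By Poincar\'e duality, $\mathcal H$ is determined by $g$ and
by the cubic form $\mu$ on $\mathcal H^2$, which is defined up to a non-zero
factor. So we need a simply connected $M$ with this cubic form and with
$$
 \chi(M)=2+2b-2g .
$$

In both cases below we form a chain from a few distinct classes, each repeated
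several times, with exactly one class occurring only once. We give each term a
rational {\em time}. The times are distinct, and the times of the copies of any
one class add up to zero. We number the terms so that $t_1<\dots<t_m$. Then
$\sum t_jC_j=0$, so while all the $g_j$ are the identity we have the solution
$$
 \xi=(0;-t_1,\dots,-t_m).
$$
Fix a rational number $t>t_m$. The coefficients $e_j=t-t_j$ of $\xi+t\vartheta$
are positive and strictly decreasing.

\begin{theorem}\label{thm:big}
Theorem \ref{thm:main} holds when $b\geq2$.
\end{theorem}

\begin{proof}
{\em Step 1: the threefold.} Let $X\subset\PP^3$ be a smooth surface of large
degree, with hyperplane class $H$. Choose $w\in H^2(X;\ZZ)$ orthogonal to $H$
and of positive square. Let $q$ be the intersection form on the orthogonal
complement $W_0$ of $H$ and $w$ in $H^2(X)$. For large degree, both of its
indices are large. By Meyer's theorem, $W_0$ then contains $b-1$ orthogonal
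hyperbolic planes. So every rational quadratic space of dimension $b-1$,
degenerate or not, embeds in $(W_0,q)$.

Let $n=4\binom{b+1}{3}$. Let $Y$ be the blow-up of $X\times\PP^1$ at $n+1$
points, with exceptional planes $G_0,\dots,G_n$, and let $F$ be the class of
$X\times\{\mathrm{pt}\}$. For a large integer $\lambda\geq2$, the class
$$
 h=\lambda(H+F)-\textstyle\sum G_i
$$
is very ample. It has degree $1$ on a line $\ell\subset G_0$, so it is
primitive. The manifold $Y$ is simply connected, its homology is torsion free,
and $\chi(Y)=2+2\dim A$. The class $c_1(Y)$ is a multiple of $H$ plus
$2F-2\sum G_i$, so it is not proportional to $h$. Put
$$
 A'=\Big\{y=y_0+\sum_{i=1}^n l_iG_i\ \Big|\ y_0\in W_0,\ \sum l_i=0\Big\}
 \subset A .
$$
The product of $y\in A'$ with any two of $H$, $F$, $\sum G_i$, $w$ vanishes. So
does the product of $w$ with any two of $H$, $F$, $\sum G_i$. Moreover
\begin{equation}\label{eq:Aprime}
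 \la y^3\ra=\sum l_i^3,\qquad \la hy^2\ra=\lambda q(y_0)-\sum l_i^2,\qquad
 \la wy^2\ra=\la w^3\ra=0 .
\end{equation}

We claim that, for any cubic form $\mu'$ and any quadratic form $q'$ on a space
$W$ of dimension $b-1$, there is an injective linear map $y\colon W\to A'$ with
\begin{equation}\label{eq:universal}
 \la y(v)^3\ra=\mu'(v),\qquad \la h\,y(v)^2\ra=q'(v).
\end{equation}
Indeed, apply to each monomial of $\mu'$ the identity
$$
 24\alpha\beta\gamma=(\alpha+\beta+\gamma)^3+(\alpha-\beta-\gamma)^3
 +(\beta-\alpha-\gamma)^3+(\gamma-\alpha-\beta)^3 .
$$
We obtain rational linear forms $l_1,\dots,l_n$ with $\sum l_i=0$ and
$\sum l_i^3=\mu'$. Then take for $y_0$ an embedding of the quadratic form
$(q'+\sum l_i^2)/\lambda$ in $W_0$.

\smallskip
{\em Step 2: the chain.} Take $D$ as in Section \ref{sec:spheres}, with $k$
large. We may assume that $D$ contains $\ell$, since the twisted conormal bundle
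of $\ell$ has rank $2$ and is generated by global sections for large $k$. Let
$P\in\Lambda$ be the class of $\ell$. It is the class of a symplectic sphere,
with $h\cdot P=1$ and $P^2=-k-2$.

In $D$, the subspace $A'$ is orthogonal to $h$, $N$, $w$ and $P$. It is
non-degenerate, since $y^2=(k\lambda+2)q(y_0)-(k+2)\sum l_i^2$. The class $w$ is
orthogonal to $h$, $N$ and $P$, and $w^2>0$. Put
$$
 m=\rk\Lambda-2\dim A+b+1-g,
$$
$$
 n_0=2h\cdot N,\quad n_1=2,\quad n_2=3,\quad n_3=5,\quad n_4=m-n_0-11,
 \quad n_5=1 .
$$
Then $\sum n_i=m$. Since $m$ grows like $k^3$ and $n_0$ like $k^2$, we have
$n_4\geq2$ for large $k$. We also take $k$ so large that
$r\geq\dim A+b+10$.

The class $P$ is not in $\QQ h+A'$, because it is orthogonal to $A'$ and has
negative square. So there is $z\in\Lambda$, orthogonal to $h$ and $A'$, with
$p=P\cdot z>0$. Take a hyperbolic plane orthogonal to $A$, $P$ and $z$, with
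standard basis $u,u'$. For an integer $\alpha$, choose $\beta\in\ZZ$ so that
$\delta=z-\alpha w+u+\beta u'$ is a root. By Proposition \ref{prop:roots}, it is
the class of a Lagrangian sphere. Hence
$$
 P'=r_\delta(P)=P+p\,\delta
$$
is the class of a symplectic sphere. It is orthogonal to $A'$, and
$h\cdot P'=1$. As $\alpha\to\infty$, we have $w\cdot P'\to-\infty$, and the
square of the projection of $P'$ to $A$ tends to $+\infty$, whereas
$P'^2=-k-2$. Fix $\alpha$ so large that $P'\notin A$, the space $A+\QQ P'$ is
non-degenerate, and
\begin{equation}\label{eq:wpos}
 -n_0\,w\cdot P'>(n_1+n_2+n_3+n_4)\,w^2 .
\end{equation}

Next take a copy of $U^4$ orthogonal to $A$ and $P'$, with standard bases
$u_i,u_i'$. For integers $p_{ij}$, where $1\leq j<i\leq4$, put
$$
 z_i=u_i-\big(1+\tfrac12w^2\big)u_i'+\sum_{j<i}p_{ij}u'_j ,\qquad
 \delta_i=w+z_i\quad(1\leq i\leq4),
$$
$$
 \delta_5=2N-n_0P'-\sum_{i=1}^4n_i\delta_i .
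$$
Then $z_i\cdot z_j=p_{ij}$ for $j<i$, and $\delta_1,\dots,\delta_4$ are roots.
The square of $\delta_5$ is an even constant plus $2\sum_{j<i}n_in_jp_{ij}$. As
$6$, $10$ and $15$ have no common factor, we can choose the $p_{ij}$ so that
$\delta_5$ is a root. This remains true if we add a multiple of
$(n_3n_4,-n_1n_2)$ to $(p_{21},p_{43})$. The Gram determinant of the $z_i$ is a
polynomial of degree $4$ in that multiple, so we may also assume that it is
non-zero.

The five roots $\delta_i$ are orthogonal to $h$ and $A'$. They satisfy
$w\cdot\delta_i>0$, where we use \eqref{eq:wpos} for $i=5$. We have
$\delta_i\cdot u_i'=1$ for $i\leq4$, while $\delta_5\cdot u_1'=-2$ and
$\delta_5\cdot u_2'=-3$. By Proposition \ref{prop:roots}, all five are classes
of Lagrangian spheres.

Our chain consists of $n_0$ copies of $P'$ and $n_i$ copies of each $\delta_i$,
ordered by times as above. Its sum is $2N$. It satisfies condition (a) of
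Proposition \ref{prop:reglue}, because its span together with $A$ is the
orthogonal sum of $A+\QQ P'$ and the span of the $z_i$.

The classes $h,P',\delta_1,\dots,\delta_5$ are linearly independent, since
$h,N,P',z_1,\dots,z_4$ are independent and $w\in A$. Explicitly, in any relation
the coefficients of $\delta_1,\dots,\delta_4$ and of $P'$ must be
$n_1,\dots,n_4$ and $n_0$ times that of $\delta_5$, and what remains is a
relation between $N$ and $h$. When we write $N_j$ in terms of $P'$ and the
$\delta_i$, the coefficients of $\delta_2$, $\delta_3$ and $\delta_5$ are not
integers, because $n_2$, $n_3$ and $n_5$ are odd. So they are non-zero, and
\begin{equation}\label{eq:indep}
 h,\ N_j,\ C_j\ \text{ are linearly independent for every } j .
\end{equation}

\smallskip
{\em Step 3: the subspace.} Choose a rational number $K$ so large that the
solution $\zeta=\xi+Kw$ satisfies
\begin{equation}\label{eq:area}
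 \kappa_j(\zeta)\cdot C_j>0\quad\text{whenever } C_j\text{ is one of the roots.}
\end{equation}
This is possible since $w\cdot\delta_i>0$. All the $C_j$ are orthogonal to $A'$.
So \eqref{eq:cube} and \eqref{eq:Aprime} show that, for $y\in A'$ and
$u,s\in\QQ$, the cube of the solution $uh+y+s\zeta$ is
$$
 2\la h^3\ra u^3+u\big(6\la hy^2\ra+c_1s^2\big)+2\la y^3\ra+c_2s^3 ,
$$
for some rational constants $c_1,c_2$.

Normalize $\mu$ so that $\mu(a)=2\la h^3\ra$. Let $W\subset\mathcal H^2$ be the
hyperplane of classes $v$ with $a^2v=0$. Then
$\mu(ua+v)=2\la h^3\ra u^3+u\,Q(v)+\mu(v)$ for some quadratic form $Q$ on $W$.
Choose a non-zero linear form $s$ on $W$. By \eqref{eq:universal}, there is an
injective linear map $y\colon W\to A'$ with
$$
 2\la y(v)^3\ra=\mu(v)-c_2s(v)^3,\qquad 6\la h\,y(v)^2\ra=Q(v)-c_1s(v)^2 .
$$
Therefore the map
$$
 \iota\colon\mathcal H^2\to\Sol,\qquad \iota(ua+v)=uh+y(v)+s(v)\zeta,
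$$
preserves the cubic forms. Let $V=\iota(\mathcal H^2)+\QQ\vartheta$.

Suppose that the $j$-th component of $\iota(ua+v)+u'\vartheta$ is a multiple of
$C_j$. Projecting to $A'$ gives $y(v)=0$, so $v=0$. Then $u=u'=0$ by
\eqref{eq:indep}. Hence $\dim V=b+1$, and condition (b) of Proposition
\ref{prop:reglue} holds. Condition (c) says that $\rk\Lambda-g\leq\rk\Lambda$,
and (d) holds by the choice of $k$. So we can choose the $g_j$ in such a way
that $\Sol=V$.

\smallskip
{\em Step 4: positivity.} Take $v\in W$ with $s(v)=1$, and put
$x=\iota(v)+t\vartheta\in V$. We show that $h+\epsilon x$ is positive for every
small rational $\epsilon>0$. Condition (P1) is clear. The classes
$\kappa_j(h+\epsilon x)=h+\epsilon\kappa_j(x)$ are represented by the forms
$\omega_D+\epsilon\eta$, where $\eta$ is any closed form of class $\kappa_j(x)$.
For $j=1$ and $j=m+1$ we can take $\eta$ to be defined on $Y$. This gives (P2).

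If $C_j=P'$, its $\omega_D$-symplectic sphere remains symplectic for small
$\epsilon$. If $C_j$ is a root, represent it by an $\omega_D$-Lagrangian sphere.
By \eqref{eq:area}, we have $\kappa_j(x)\cdot C_j=\kappa_j(\zeta)\cdot C_j>0$.
So we can choose $\eta$ to restrict to a positive area form on this sphere,
which then becomes symplectic (this is Gompf's perturbation \cite{Go}).

Finally, let $r_\delta$ be a factor of $g_{j-1}$. The space $V_{j-1}$ contains
$h$ and $\kappa_j(x)$. So $\delta\in h^\perp$ and $\delta\cdot h^\perp=\ZZ$, and
by Proposition \ref{prop:roots} the root $\delta$ is the class of an
$\omega_D$-Lagrangian sphere. As $\kappa_j(x)\cdot\delta=0$, we can choose
$\eta$ to restrict to zero on this sphere. It is then Lagrangian for
$\omega_D+\epsilon\eta$, and its Dehn twist induces $r_\delta$. Only finitely
many forms $\eta$ are involved, all chosen before $\epsilon$. So (P3) holds for
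small $\epsilon$.

Proposition \ref{prop:manifold} now gives a simply connected symplectic manifold
$M$ with $H^2(M)=V/\QQ\vartheta\cong\mathcal H^2$, with cubic form $\mu$, and
with symplectic class $a+\epsilon v$. All the $C_j$ are spheres, so
$$
 \chi(M)=2(2+2\dim A)-2(2+\rk\Lambda)+2m=2+2b-2g .
$$
\end{proof}

This construction needs the two classes $h$ and $x$ to survive. For $b=1$ we
must remove $h$ as well. We can do so when $D$ is a K3 surface, thanks to the
following consequences of the Torelli theorem.

\begin{lemma}\label{lem:K3}
Let $\omega$ be a K\"ahler form on a K3 surface, with class $\kappa$.
\begin{enumerate}
\item[(i)] If $\delta$ is a root with $\kappa\cdot\delta=0$, then $r_\delta$ is
induced by a symplectomorphism.
\item[(ii)] If $C$ is a primitive class with $C^2\geq-2$ and $\kappa\cdot C>0$,
then $C$ is represented by a connected symplectic surface.
\end{enumerate}
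\end{lemma}

\begin{proof}
By the Torelli theorem and the surjectivity of the period map for K\"ahler
classes \cite[Chapter VIII]{BHPV}, marked K3 surfaces with K\"ahler class
$\kappa$ correspond to oriented positive $2$-planes $\Pi\subset\kappa^\perp$
such that no root is orthogonal to $\Pi+\RR\kappa$. The excluded planes form a
locally finite union of submanifolds of codimension $2$. So the parameter space
has two components, distinguished by the orientation of the positive $3$-plane
$\Pi+\RR\kappa$. Apply Moser's theorem to the Ricci-flat K\"ahler forms along a
path. We find that two K\"ahler forms in the same component are related by a
symplectomorphism which respects the markings.

The reflection $r_\delta$ fixes $\kappa$ and preserves the orientation of
positive $3$-planes. Changing the marking by $r_\delta$ therefore keeps us in
the same component. This proves (i).

For (ii), take a positive $3$-plane containing $\kappa$, and intersect it with
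$C^\perp$. Perturb the resulting $2$-plane inside $C^\perp$ to a plane $\Pi'$
whose orthogonal complement meets $\Lambda$ in $\ZZ C$. The $3$-plane
$\Pi'+\RR\kappa$ is positive and is orthogonal to no root. So it is spanned by
the K\"ahler classes of a hyperk\"ahler metric on a marked K3 surface. We can
choose the orientation so that the K\"ahler form $\omega'$ of this metric with
class $\kappa$ lies in the same component as $\omega$.

Let $J$ be the complex structure of this metric which has period plane $\Pi'$
and whose K\"ahler class pairs positively with $\kappa$. Then $\omega'$ tames
$J$. The Picard group of $J$ is $\ZZ C$, and $C$ has positive degree. Hence
$|C|$ contains a smooth connected curve \cite[Chapter VIII]{BHPV}. This curve is
symplectic for $\omega'$, and we transport it to $\omega$.
\end{proof}

\begin{theorem}\label{thm:one}
Theorem \ref{thm:main} holds when $b=1$.
\end{theorem}

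\begin{proof}
Let $Y=\PP^3$, let $h$ be the hyperplane class, and let $D$ be a quartic. So
$h^2=4$ and $N=4h$. Consider the even lattice with basis
$h,\delta_1,\delta_2,\delta_3$, where
$$
 h^2=4,\qquad \delta_i^2=-2,\qquad h\cdot\delta_i=1,\qquad
 \delta_i\cdot\delta_j=p_{ij}\ \ (i\neq j).
$$
The primitive vector $C=8h-3\delta_1-5\delta_2-13\delta_3$ has $h\cdot C=11$ and
$$
 C^2=-486+2\,(15p_{12}+39p_{13}+65p_{23}).
$$
We can choose the integers $p_{ij}$ so that $C^2=2g-2$. The possible choices
form a lattice in an affine plane. On this plane the Gram determinant is a
polynomial with leading term $8p_{12}p_{13}p_{23}\neq0$. So we may assume that
our lattice is non-degenerate. It has rank $4$ and at most $3$ positive squares,
so it embeds primitively in the K3 lattice $\Lambda$
\cite[Theorem 1.12.4]{Ni}. Primitive vectors of square $4$ in $\Lambda$ are
equivalent, so we may assume that $h$ goes to the hyperplane class.

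Form a chain with $m=22$ from $3$ copies of $\delta_1$, $5$ copies of
$\delta_2$, $13$ copies of $\delta_3$, and one copy of $C$. Its sum is $8h=2N$.
Choose the times so that $C_1=C_m=\delta_1$ and $C_2=C_{m-1}=\delta_2$.

We claim that $h,N_j,C_j$ are independent for $2\leq j\leq m-1$. Suppose not,
and count how often $\delta_1,\delta_2,\delta_3,C$ occur among $C_1,\dots,C_j$.
Apart from the entry corresponding to $C_j$, the vector of counts must be
proportional to $(3,5,13,1)$. The remaining three entries of $(3,5,13,1)$ have
no common factor, so the ratio is $0$ or $1$. In the first case
$C_1=\dots=C_j$, and in the second case $C_j=\dots=C_m$. Both contradict the
choice of times.

Put $x=h+\epsilon(\xi+t\vartheta)$ and $V=\QQ x+\QQ\vartheta$, where
$\epsilon>0$ is a small rational number. By the claim, condition (b) of
Proposition \ref{prop:reglue} holds. Condition (a) holds by construction, (c)
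reads $22\leq22$, and (d) is clear. For small $\epsilon$ we also have
$\kappa_j(x)\cdot C_j>0$ for all $j$. The classes $\kappa_1(x)$ and
$\kappa_{m+1}(x)$ are positive multiples of $h$. By the local Torelli theorem
and the stability of K\"ahler metrics, each $\kappa_j(x)$ is the class of a form
$\omega_j\in\cU$ which is K\"ahler for a nearby complex structure.

Fix such an $\epsilon$, and apply Proposition \ref{prop:reglue} to obtain
$\Sol=V$. The reflections in $g_{j-1}$ have roots orthogonal to $\kappa_j(x)$.
So Lemma \ref{lem:K3} shows that $x$ is positive. By Proposition
\ref{prop:manifold} we get a simply connected symplectic manifold $M$ with
$b_2(M)=1$. By adjunction, $21$ of the $C_j$ are spheres and the other one has
genus $g$. Hence
$$
 \chi(M)=8-48+42+(2-2g)=4-2g .
$$
So $H^*(M)\cong\mathcal H$, and we can choose the isomorphism to send $[\omega]$
to $a$.
\end{proof}

Theorems \ref{thm:big} and \ref{thm:one} together prove Theorem \ref{thm:main}.

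\begin{remark}
A blow-up along $C_j$ subtracts $E_j$ both from $c_1$ and from the class of $D$.
So $c_1(M)$ is the solution $(c_1(Y)-N;0,\dots,0)$. In Theorem \ref{thm:one}
this is zero, and $H^2(M;\ZZ)$ is torsion free since $M$ is simply connected.
Thus there are simply connected compact symplectic $6$-manifolds with $c_1=0$,
$b_2=1$ and any even $b_3$. In Theorem \ref{thm:big}, $c_1(M)$ is a negative
multiple of $a$, and the pair $(Y,D)$ depends only on the Betti numbers.

The proof uses that $H^2(D)$ is the middle cohomology of $D$, on which Dehn
twists act. In dimension $8$, where non-formal examples first appear \cite{FM},
one would have to prescribe classes below the middle degree of $D$, together with
their Massey products. We do not know whether every simply connected compact
almost complex $8$-manifold with a class $a\in H^2$ such that $a^4>0$ has the
rational homotopy type of a symplectic manifold.
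\end{remark}

\end{document}
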